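\documentclass[11pt]{article}
\usepackage{amssymb,amsthm,amsmath}
\def\PP{\mathbb P}\def\ZZ{\mathbb Z}\def\RR{\mathbb R}\def\QQ{\mathbb Q}
\def\BS{\mathbb S}\def\BO{\mathbb O}
\def\cX{\mathcal X}\def\cK{\mathcal K}\def\cO{\mathcal O}\def\cE{\mathcal E}
\def\ch{{\rm ch}}\def\a{\alpha}\def\b{\beta}\def\g{\gamma}\def\s{\sigma}
\theoremstyle{plain}
\newtheorem{theo}{Theorem}[section]
\newtheorem{coro}[theo]{Corollary}
\newtheorem{lemm}[theo]{Lemma}
\newtheorem{prop}[theo]{Proposition}
\theoremstyle{definition}
\newtheorem{defi}[theo]{Definition}
\theoremstyle{remark}
\newtheorem{rema}[theo]{Remark}

\begin{document}
\title{Nondeformability of Hermitian symmetric spaces\\ via the second Chern character}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that every smooth limit of the spinor variety $\BS_6$, or of the Grassmannian $G(4,8)$, is isomorphic to it, with no K\"ahler hypothesis. For all spinor varieties $\BS_m$ with $m\ge5$, all $G(k,2k)$ with $k\ge 3$, and $E_7/P_7$, we prove the same for every limit that contains no rational curve homologous to zero.
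\end{abstract}

\section{Overview}

A compact complex manifold $S$ is {\it nondeformable} if, for every proper holomorphic submersion $\cX\to\Delta$ onto a disc with $X_t\simeq S$ for $t\ne0$, one also has $X_0\simeq S$. The irreducible Hermitian symmetric spaces of compact type are expected to be nondeformable. For projective space this was a problem of Kodaira and Spencer, solved by Siu \cite{Siu}, and quadrics were treated by Hwang \cite{Hw}. Hwang and Mok \cite{HM} settled all cases under the assumption that $X_0$ is K\"ahler. Without that assumption we know of no other case in the literature. The recent results of \cite{Li,RW} concern manifolds that are not ruled.

The limit $X_0$ is Moishezon and has Picard number one, but such a manifold may contain curves of zero or negative degree (see \cite{Ko1}, \S5.3). A line of $X_t$ could then degenerate to the union of a conic and a curve of degree $-1$. So it is not clear that $X_0$ is covered by lines, nor that the lines through a point form a compact family. The argument of \cite{HM} begins with these two facts.

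We first show that when $\ch_2(S)$ is proportional to $c_1(S)^2$, a positive definite quadratic form in the splitting type of a rational curve can take over the role of the degree. This yields lines on $X_0$ with the expected normal bundle. Next we show that no curve of nonzero degree can split off a pencil of such lines, and we estimate what happens when a curve of degree zero does. Finally we recover $S$ from the pencils, without knowing beforehand that the family of lines through a point is compact.

Our inequalities on surfaces are vector-valued versions of the Hodge index arguments used in Bogomolov's instability theorem and in \cite{MM}. The second Chern character was applied to families of rational curves on Fano manifolds in \cite{dJS,AC}. The last step adapts the method of \cite{HM}.

We do not settle the problem for every $S$. Our result is unconditional for five spaces. For two infinite series and for $E_7/P_7$ it allows arbitrary curves of negative degree, but restricts those of degree zero. The remaining Grassmannians and the Lagrangian Grassmannians are not treated.

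\section{Statements of main results}

\begin{defi}
Call $S$ {\em balanced} if it is a Grassmannian $G(k,2k)$ with $k\ge3$, the spinor variety $\BS_m$ of $D_m$ with $m\ge5$, the Cayley plane $\BO\PP^2=E_6/P_1$, or $E_7/P_7$. Set respectively
$$e=k-1,\qquad e=m-3,\qquad e=3,\qquad e=5 .$$
\end{defi}

Throughout, $S$ is balanced of dimension $n$, and $\pi:\cX\to\Delta$ is a proper holomorphic submersion with $X_t\simeq S$ for $t\neq0$. We write $X=X_0$.

\begin{theo}\label{tA} {\rm (Nondeformability.)}
If $e\le3$, then $X\simeq S$. Thus $\BS_6$ and $G(4,8)$ are nondeformable, as are $\BS_5$, $G(3,6)$ and $\BO\PP^2$.
\end{theo}

\begin{theo}\label{tB} {\rm (Criterion for all balanced spaces.)}
Suppose that the rational curves of $X$ which are homologous to zero lie in a countable union of subvarieties of codimension at least $e$. Then $X\simeq S$.
\end{theo}

\begin{coro}
If $X$ can be made projective by a modification over a subvariety of codimension at least $e$, then $X\simeq S$.
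\end{coro}

\begin{proof}
Let $\mu:\tilde X\to X$ be the modification and $A$ an ample divisor on $\tilde X$. Then $\mu^*\mu_*A-A$ is effective and exceptional. So $\mu_*A$ is positive on every curve not contained in the center of $\mu$.
\end{proof}

Let $L$ be the generator of $H^2(X,\ZZ)=H^2(S,\ZZ)$ that is ample on $S$. Write $c_1(X)=\iota L$ and $p=\iota-2$. Degrees are taken with respect to $L$, so a curve is homologous to zero exactly when its degree is zero.

The {\it type} of a nonconstant map $c:\PP^1\to X$ is the vector $a=(a_1\ge\dots\ge a_n)$ such that $c^*T_X=\oplus\,\cO(a_i)$. One always has $a_1\ge2$. We say that $c$ is {\it free} if $a_n\ge0$, a {\it line} if it has degree one, and a {\it standard line} if its type is $(2,1^p,0^{n-p-1})$. Both theorems depend on the following, which needs no hypothesis on $X$.

\begin{theo}\label{tC} {\rm (Lines survive in the limit.)}
$X$ contains free lines, and a general deformation of any free line is standard.
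\end{theo}

\section{Examples}

Let $Y\subset\PP T$, where $T=T_sS$, be the variety of tangent directions to the lines through $s\in S$. It has dimension $p$. Let $Y'\subset\PP^{p-1}$ be the analogous variety for $Y$. For balanced $S$ one has $2\ch_2(S)=\g L^2$, with the following values (for $Y$ and $Y'$ see \cite{LM}, \S3.1):
$$\begin{array}{cccccc}
S&n&\iota&\g&Y&Y'\\[2pt]
G(k,2k)&k^2&2k&2&\PP^{k-1}\times\PP^{k-1}&\PP^{k-2}\sqcup\PP^{k-2}\\
\BS_m&\binom m2&2m-2&4&G(2,m)&\PP^1\times\PP^{m-3}\\
\BO\PP^2&16&12&6&\BS_5&G(2,5)\\
E_7/P_7&27&18&8&\BO\PP^2&\BS_5 .
\end{array}$$
In the first two rows $\ch_2$ is computed from the tautological sequence. In the last two $b_4=1$, and $\g$ is determined by the fact that $Y$ has index $(\g+p)/2$, a consequence of Grothendieck--Riemann--Roch \cite{AC}. From the table,
\begin{equation}\label{num}
2e=\iota-\g,\qquad p':=\dim Y'=p-1-e,\qquad \iota\ge2\g,\qquad \iota^2/n\ge3\g/2 .
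\end{equation}
We will use four classical properties.
\begin{itemize}
\item $T$ is a minuscule module for the Levi factor of the isotropy group, so all its weight lines lie in $Y$.
\item Any two points of $Y$ are joined by a chain of two lines of $Y$.
\item The secant variety of $Y'$ is $\PP^{p-1}$.
\item The tangent lines to $Y$ span $\Lambda^2T$ (\cite{HM}; see also \cite{LM}, Proposition 5.1).
\end{itemize}

\section{Surfaces in the central fiber}

\noindent{\bf Generalities.}
We shrink $\Delta$ and make finite base changes without comment. The sections of $K_{\cX/\Delta}^{-1}$ embed the fibers over $t\ne0$. Hence $\cX$ has a modification that is projective over $\Delta$ and is an isomorphism over $t\neq 0$.

By semicontinuity $-K_X$ is big. So $X$ is a smooth proper algebraic space, and the deformation theory of \cite{Ko2}, I.2 and II.3, applies to it. Every rational curve through a very general point is free, and free curves have positive degree. Moreover $L$ is big on every surface through a very general point. Since $X$ has a Hodge decomposition, semicontinuity shows that it has the Hodge numbers of $S$.

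A meromorphic family of pointed rational curves in the fibers of $\pi$, whose general member lies over $t\ne0$ or passes through a general point of $X$, extends to a family of stable maps after a proper generically finite base change. To see this, extend it on a projective modification of $\cX$ or $X$, push down, and stabilize \cite{BM}. A {\it limit line} is a limit in $X$ of lines of $X_t$. The images of limit lines form a family of dimension at most $n+\iota-3$. They cover $X$, so $X$ contains free curves.

Let $\psi$ be the class of the cotangent line at the marked point. It is a $\QQ$-line bundle on the coarse moduli space. On a complete one-parameter family, $\psi$ has nonnegative degree if the marked component of the general member is contracted, because $\psi$ is nef on $\overline M_{0,r}$. The same holds if the marked point has constant image, because the first nonzero jet is then a section of a positive power of $\psi$. If in addition the members are irreducible and sweep out a surface, the degree is positive, since a contracted section has negative square.

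\medskip\noindent{\bf The quadratic form.}
For $u,v\in\RR^n$ set
$$\deg u=\frac1\iota\sum u_i,\qquad Q(u,v)=\sum u_iv_i-\g\deg u\,\deg v,\qquad Q(u)=Q(u,u).$$
By Cauchy--Schwarz and (\ref{num}), $Q$ is positive definite and
\begin{equation}\label{cs}
Q(u)\ge\tfrac\g2(\deg u)^2 .
\end{equation}

Let $\phi:\Sigma\to X$ be a holomorphic map from a smooth projective surface, and let $\cE=\phi^*T_X$. A {\it flag} is a chain $\cE_1\subset\dots\subset\cE_n=\cE$ of saturated subsheaves with $\cE_i$ of rank $i$. Set $\xi_i=c_1(\cE_i/\cE_{i-1})$. Then $\xi$ is a vector of divisor classes with $\deg\xi=\phi^*L$, and the intersection form defines a number $Q(\xi)$.

Suppose $\Sigma$ is ruled and its general fiber $f$ has type $b$. Splitting $\cE$ on the generic fiber and saturating gives flags with $\xi\cdot f=b$. We call them {\it adapted}.

\begin{lemm}\label{flag}
Let $C\subset\Sigma$ be a smooth curve.
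\begin{enumerate}
\item $Q(\xi)\ge0$, with equality only if all the $\cE_i$ are subbundles.
\item If $\cE|_C$ is a sum of line bundles of degrees $a_1\ge\dots\ge a_n$, then $Q(\xi\cdot C,b)\le Q(a,b)$ for every nonincreasing $b$. In particular $Q(\xi\cdot C,b)\le0$ if $\phi$ contracts $C$.
\item If $Q(\xi)=0$ and a line bundle of degree $\lambda$ maps nontrivially to $\cE|_C$, then $\xi\cdot C$ has an entry $\ge\lambda$. In particular it has an entry $\ge2$ if $C$ is rational and not contracted.
\end{enumerate}
\end{lemm}

\begin{proof}
Each $\cE_i/\cE_{i-1}$ is a line bundle tensored with the ideal of a finite scheme $Z_i$. The relation $2\ch_2=\g L^2$ is topological, so it holds on $X$. It gives $Q(\xi)=2\sum{\rm length}\,Z_i$, which proves (1).

We have $\deg\cE_i|_C\le a_1+\dots+a_i$, with equality for $i=n$. Summation by parts gives (2).

For (3), the line bundle maps nontrivially to some graded piece of the flag.
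\end{proof}

We record two numerical facts.

\begin{lemm}\label{n1}
Let $\a\in\ZZ^n$ have nonzero integral degree. Then $Q(\a)\ge2e$, and the inequality is strict if $\a$ has an entry $\ge2$.
\end{lemm}

\begin{proof}
Let $d=|\deg\a|$. Since $\a_i^2\ge|\a_i|$,
$$Q(\a)\ge d\iota-\g d^2=2e+(d-1)(\iota-\g(d+1)),$$
and the inequality is strict if some $\a_i\ge2$. This suffices if $d=1$ or $\iota\ge\g(d+1)$. Otherwise (\ref{cs}) gives $Q(\a)\ge\g d>\iota-\g$.
\end{proof}

\begin{lemm}\label{n2}
Let $r\ge2$, and let $a\in\ZZ^n$ have degree one, with $0\le a_i\le r$. Let $\a\in\ZZ^n$ have integral degree $d$. Then
$$D(\a):=rQ(\a)-2Q(a,\a)\ge0 .$$
If $D(\a)=0$, then either $d=0$ and $r\a_i\le a_i$ for all $i$, or else $r=2$ and $d=1$.
\end{lemm}

\begin{proof}
There are two identities,
\begin{align*}
D(\a)&=\sum\a_i\big(r(\a_i+1)-2a_i\big)-rd\iota-\g d(rd-2)\\
&=\sum(\a_i-1)(r\a_i-2a_i)+(rd-2)(\iota-\g d),
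\end{align*}
and in both every term under the summation sign is nonnegative. If $d=0$, the first gives $D\ge0$. In case of equality, $\a_i>0$ forces $\a_i=1$ and $a_i=r$.

Now let $d\ne0$ and $h=\max(d,1-d)$. Suppose $\g h<\iota$. For $d>0$ the second identity gives the claim. For $d<0$ the first gives $D\ge r|d|(\iota-\g h)>0$.

Suppose $\g h\ge\iota$, so that $h\ge2$. By (\ref{cs}) and $Q(a)\le r\iota-\g$,
$$D(\a)=rQ\Big(\a-\frac ar\Big)-\frac{Q(a)}r\ \ge\ \g\Big(d^2-d-h+\frac3{2r}\Big).$$
This is positive, because $d^2-d=h(h-1)$.
\end{proof}

\section{Proof that lines survive}

\noindent{\bf Strategy.}
We choose a free curve whose type minimizes $Q$. If it is not a line, we place it on a surface ruled by components of limit lines, and compare its type with that of the ruling. To determine the type of a general line, we deform it while fixing as many points as possible. Theorem \ref{tC} is the conjunction of the next two propositions.

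\begin{prop}
Let $c$ be a free curve whose type $a$ minimizes the positive integer $Q(a)$. Then $c$ is a line.
\end{prop}

\begin{proof}
Suppose $c$ has degree $d\ge2$. By minimality it is not a multiple cover, so the images of its deformations depend on $n+\iota d-3$ parameters. Passing to a general deformation does not increase $Q(a)$. We may therefore assume that $c$ passes through a very general point and is not a component of a limit line.

\smallskip\noindent{\bf Construction of a ruled surface.}
Deform $c$ to maps $c_t:\PP^1\to X_t$. For $t\ne0$, Grothendieck's theorem reduces the structure group of $c_t^*T_S$ to a maximal torus of the Levi factor. So $c_t^*T_S$ is a sum of weight line bundles, one of which has degree at least two. Weight lines are tangent to lines of $S$. We thus obtain a family of lines pointed at $c_t(s)$, $s\in\PP^1$, on which $\psi$ has degree at most $-2$.

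Such families are parametrized by an open subset of a relative Hilbert scheme, whose countably many components are projective over $\Delta$. So we may choose them meromorphically in $t$. Extend them to stable maps over a generically finite cover of $\PP^1\times\Delta$.

On the components of the central fiber that do not dominate $\PP^1$, the marked point is constant and $\psi$ has nonnegative degree. Hence there are a smooth curve $B$, a map $g:B\to\PP^1$ of degree $\nu$, and a family of limit lines over $B$, pointed at $c\circ g$, with $\psi\cdot B\le-2\nu$. We may take $g$ Galois. The stable map over a general point of $B$ depends only on the image of that point under $g$.

Since $\psi\cdot B<0$, the general marked component $f$ is not contracted. These components sweep out, after resolution, a ruled surface $\Sigma\to B$ with a map $\phi$ to $X$. It has a section $\s$ with $\s^2\ge2\nu$ and $\phi|_\s=c\circ g$. The curve $f$ passes through a very general point, so it is free. Its type $b$ therefore satisfies $Q(b)\ge Q(a)$.

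\smallskip\noindent{\bf The inequality.}
Take an adapted flag and set $\a=\xi\cdot\s$. Then
$$\xi=b\s+(\a-\s^2b)f+\zeta,$$
where the entries of $\zeta$ are orthogonal to $\s$ and $f$. By the Hodge index theorem $Q(\zeta)\le0$, with equality only if $\zeta=0$. We have $0\le Q(\xi)=2Q(\a,b)-\s^2Q(b)+Q(\zeta)$, so Lemma \ref{flag} gives
$$2\nu Q(b)\le\s^2Q(b)\le2Q(\a,b)\le2\nu Q(a,b)\le\nu\big(Q(a)+Q(b)\big)\le2\nu Q(b).$$
Thus $a=b$ and $\s^2=2\nu$. Moreover every adapted flag satisfies $\zeta=0$, $Q(\xi)=0$ and $Q(\a,b)=\nu Q(a,b)$.

\smallskip\noindent{\bf The case of equality.}
The last equality says that whenever $b_i>b_{i+1}$, the bundle $\cE_i|_\s$ is a step of the Harder--Narasimhan filtration of $\cE|_\s=\oplus\, g^*\cO(a_j)$. Between two such steps, an adapted flag can be prescribed arbitrarily at the generic point of $\s$. So we may arrange that the flag induces on $\s$ the filtration by the summands. Then $\a=\nu a$ and
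$$\xi=aH,\qquad H=\s-\nu f,\qquad H^2=0,\qquad \phi^*L=dH .$$

If $H$ is nef, then $\phi^*L$ is not big, so $\phi(\Sigma)$ is a curve. Then $f$ and $c$ have the same image, contrary to our choice of $c$.

So $H$ is not nef. It is pulled back from a $\PP^1$-bundle over $B$. Hence there is exactly one curve $R\subset\Sigma$ with $H\cdot R<0$, and $R$ is a section. It is not contracted by $\phi$, as it has negative degree.

Since $b=a$, the curve $f$ is not a multiple cover. The Galois group of $g$ therefore acts birationally on $\Sigma$, preserving $\phi$, and hence preserving $R$. So $\phi|_R$ factors through $g$, and $g^*T_{\PP^1}$ maps nontrivially to $\cE|_R$. But every entry of $\xi\cdot R=a(H\cdot R)$ is at most zero. This contradicts Lemma \ref{flag}(3).
\end{proof}

\begin{prop}
A general deformation $c$ of a free line is standard.
\end{prop}

\begin{proof}
Let $a$ be the type of $c$ and let $r=a_1$. If $c$ is not standard, then $r\ge3$ or $a_1=a_2=2$. Fix distinct points $s_1,\dots,s_r\in\PP^1$. By generic smoothness, the deformations of $c$ that keep the values $c(s_i)$ form a smooth germ with tangent space $H^0(c^*T_X(-r))$. Hence they are not all reparametrizations.

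We obtain a smooth projective curve $B$ and a rational map $\PP^1\times B\dashrightarrow X$ that contracts each $\{s_i\}\times B$. Its image is a surface through a very general point. Resolve it by point blow-ups to $\phi:\Sigma\to X$. Then $\phi^*L$ is big.

Let $F$ be the class of $\{s\}\times B$ and $f$ that of a fiber over $B$. Let the $E_j$ be the total transforms of the exceptional curves. The strict transform of $\{s_i\}\times B$ is $\s_i=F-\sum_{j\in I_i}E_j$, where the sets $I_i$ are disjoint. Let $I$ be their union. For an adapted flag write
$$\xi=aF+\b f-\sum\a_jE_j,\qquad \theta_i=\xi\cdot\s_i=\b-\sum_{j\in I_i}\a_j .$$
Eliminating $\b$ from $Q(\xi)=2Q(a,\b)-\sum Q(\a_j)$, we find
$$0\le rQ(\xi)=2\sum_iQ(\theta_i,a)-\sum_{j\in I}D(\a_j)-r\sum_{j\notin I}Q(\a_j).$$
By Lemmas \ref{flag} and \ref{n2}, no term on the right is positive. So $Q(\xi)=0$, $D(\a_j)=0$ for $j\in I$, and $\a_j=0$ for $j\notin I$. Since $\deg\theta_i=0$, we also have $r\deg\b=\sum\deg\a_j$.

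If $r\ge3$, all the $\a_j$ have degree zero. Then $\phi^*L=F$, which is not big.

Suppose $r=2$. Then $\deg\a_j\in\{0,1\}$, whence $(\phi^*L)^2=0$. The class $\xi$ is pulled back from the surface obtained by performing only the blow-ups in $I$. The fibers of that surface are reduced chains joining $\s_1$ to $\s_2$.

Now $D(\a)=D(a-\a)$. So by Lemma \ref{n2}, the value of $\xi$ on any initial segment of a chain is $u$ or $a-u$, where $\deg u=0$ and $2u_i\le a_i$. On a component of negative degree, $\xi$ would thus take a value $u+u'-a$, which has no positive entry. Lemma \ref{flag}(3) forbids this.

Each chain therefore has one component of degree one, and the others have degree zero. So $\phi^*L$ is pulled back from a class $H$ on a $\PP^1$-bundle, with $H\cdot f=1$ and $H^2=H\cdot\s_1=0$. Such an $H$ is numerically the class of the image of $\s_1$. It is nef of square zero, so again $\phi^*L$ is not big.
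\end{proof}

\section{Proofs of the nondeformability theorems}

\noindent{\bf Strategy.}
The planes of $X_t$ that contain a deformation of a standard line converge to rational maps $\PP^2\dashrightarrow X$. We show that, under the hypothesis of either theorem, these maps are holomorphic. This lets us recover $Y'$, then $Y$, and then $S$.

Fix a very general $x\in X$ and a local section $x(t)$ of $\pi$ through it. Let $\cK\to\Delta$ be the space of lines pointed at $x(t)$. All of them are free, so $\cK$ is smooth over $\Delta$. Its fiber $K_t$ is $Y$ for $t\ne0$, while $K_0$ could be noncompact or disconnected.

Let $\tau_t:K_t\dashrightarrow\PP T_{x(t)}X_t$ be the tangent map. Standard lines are dense in $K_0$ by Theorem \ref{tC}, and $\tau=\tau_0$ is an immersion at each of them. We fix a standard line $c\in K_0$.

\subsection{Planes}

\begin{defi}
Fix a line $\ell\subset\PP^2$ and a point $o\in\ell$. A {\em plane through $c$} is a rational map $\phi:\PP^2\dashrightarrow X$ which is holomorphic near $\ell$, is an immersion at $o$, and restricts on $(\ell,o)$ to the pointed line $c$.
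\end{defi}

The lines through $o$ give a curve in $K_0$, the {\it pencil} of $\phi$, which $\tau$ maps birationally to a line. Its tangent at $c$ is the {\it direction} $\eta\in\PP T_cK_0=\PP^{p-1}$ of $\phi$. Since $\tau$ is an immersion at $c$, the direction determines the pencil. It then determines $\phi$ up to the three-dimensional group $\Gamma$ of projectivities fixing $\ell$ pointwise. Indeed, a birational map of $\PP^2$ that is biholomorphic at $o$, fixes $o$ and permutes the lines through $o$ is linear.

\begin{lemm}\label{limit}
Let $B_u$, $u\ne0$, be a meromorphic one-parameter family consisting either of lines of $K_u\simeq Y$ through points $c_u\to c$, or of pencils of planes through $c$. Then the limit of their directions is the direction of a plane $\phi$ through $c$. If $\phi$ is holomorphic, then for small $u$ the $B_u$ are complete curves in $\cK$ converging to the pencil of $\phi$.
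\end{lemm}

\begin{proof}
Complete the $B_u$ to curves of stable maps. They have $\psi$-degree one. Their limit is a connected cycle through $c$, of $\psi$-degree one, and $\psi$ is nonnegative on each component. Let $B$ be the normalization of a component through $c$.

The derivative at the marked point is a section of $\psi\otimes T_xX$ that defines $\tau$, and $\tau|_B$ is not constant. It follows that $\psi\cdot B=1$, that $\tau$ maps $B$ isomorphically onto a line, and that every member of $B$ is immersed at its marked point. It also follows that $B$ has multiplicity one and that the other components have $\psi$-degree zero.

Over a Galois cover of $B$ that carries a family of stable maps, the marked components form a $\PP^1$-bundle. An automorphism of a member is trivial on its marked component, since that component is immersed at the marked point. So the bundle descends to $B$, with a section of square $-1$. The map to $X$ is holomorphic near this section and near the fiber $c$. Contracting the section gives the plane $\phi$. It has the required direction, because the lines $\tau(B_u)$ converge to $\tau(B)$.

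If $\phi$ is holomorphic, then $B\subset K_0$. Suppose another component met $B$. It would meet it at a line immersed at $x$, and it would have $\psi$-degree zero. The derivative at the marked point would then vanish nowhere on it and trivialize $\psi$. So the germs at $x$ of its members would be graphs over one fixed tangent line. Their Taylor coefficients would be holomorphic functions on a complete curve, hence constant, which is absurd. Therefore the limit cycle is $B$.
\end{proof}

\begin{lemm}\label{zero}
Let $\phi:\Sigma\to X$ be the minimal resolution of a plane through $c$. Then every exceptional curve has degree zero. Equivalently, $\phi^*L$ is the class $H$ of a line of $\PP^2$.
\end{lemm}

\begin{proof}
Blow up $o$ as well, with exceptional curve $\s$. The ruling $H-\s$ has the standard type $a$, and $Q(a)=\iota+2-\g=2e+2$. For an adapted flag,
$$\xi=(a+\theta)H-\theta\s-\sum\a_jE_j,\qquad \theta=\xi\cdot\s,$$
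so that $Q(\xi)=Q(a)+2Q(a,\theta)-\sum Q(\a_j)$.

Here $Q(a,\theta)=\deg\cE_1|_\s+\deg\cE_{p+1}|_\s$, and $\cE|_\s$ is trivial. The sheaf $\cE_1$ is generically the tangent line to the ruling, which moves along $\s$. Hence $Q(a,\theta)\le-1$ and
$$Q(\xi)+\sum Q(\a_j)\le2e .$$

Suppose some $\a_j$ has nonzero degree. By Lemma \ref{n1}, $Q(\xi)=0$ and no $\a_i$ has an entry $\ge2$. But the last exceptional curve of a minimal resolution is not contracted by $\phi$. This contradicts Lemma \ref{flag}(3).
\end{proof}

\begin{lemm}\label{excess}
Suppose the minimal resolution of a plane through $c$ consists of $N\ge1$ blow-ups. Then the plane deforms, together with its resolution, in a family of nonholomorphic planes through $c$ whose directions fill a set of dimension at least $p'+2N+1$.
\end{lemm}

\begin{proof}
Extend $c$ to maps $c_t:\ell\to X_t$. Consider the triples $(t,\Sigma',\phi')$, where $\Sigma'$ is an $N$-fold blow-up of $\PP^2$ away from $\ell$ and $\phi':\Sigma'\to X_t$ extends $c_t$. The pairs $(t,\Sigma')$ form a smooth space of dimension $2N+1$. The relative tangent and obstruction spaces are $H^0$ and $H^1$ of $\cE(-H)$.

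By Serre duality $H^2(\cE(-H))=0$, since $\cE^*\otimes K_\Sigma(H)$ has no sections on a general line. By Lemma \ref{zero} and Riemann--Roch,
$$\chi(\cE(-H))=\ch_2(\cE)+c_1(\cE)\cdot\Big(-\frac{K_\Sigma}2-H\Big)=\frac{\g+\iota}2=p'+3 .$$
So the triples form a space of dimension at least $p'+2N+4$ at $(0,\Sigma,\phi)$.

Each total transform $E_j$ has degree zero and is not contracted. Both properties persist in a small deformation. As $S$ has no curves of degree zero, all nearby triples have $t=0$, and they are minimal resolutions of planes through $c$. The fibers of the direction map are finite unions of $\Gamma$-orbits, which gives the bound.
\end{proof}

\begin{prop}\label{holo}
Under the hypothesis of Theorem \ref{tA} or of Theorem \ref{tB}, every plane through $c$ is holomorphic.
\end{prop}

\begin{proof}
Suppose not. In a nonholomorphic plane of direction $\eta$, take the strict transform of a line joining $o$ to a point of indeterminacy. By Lemma \ref{zero} it has degree one, so it defines a point $j(\eta)\in K_0$. This line meets a rational curve of degree zero. Its tangent direction lies on the line through $\tau(c)$ determined by $\eta$, and differs from $\tau(c)$. So $j(\eta)$ determines $\eta$.

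\smallskip\noindent{\bf The case of Theorem \ref{tB}.}
By Lemma \ref{excess}, the lines $j(\eta)$ fill a set of dimension at least $p'+3$. On the other hand, both evaluation maps on the space of two-pointed free lines are smooth. So the lines through a very general point that meet a given subvariety of codimension at least $e$ form a family of dimension at most $p+1-e=p'+2$. This is a contradiction.

\smallskip\noindent{\bf The case of Theorem \ref{tA}.}
Lemma \ref{excess} gives $p'+2N+1\le p-1$, that is, $2N+1\le e$. So $e=3$, and $N=1$ for every nonholomorphic plane. The directions of such planes then contain a Zariski open subset of $\PP^{p-1}$. By Lemma \ref{limit}, every $\eta\in\PP^{p-1}$ is the direction of a nonholomorphic plane. Thus $j$ is a well-defined map $\PP^{p-1}\to K_0$.

This map is continuous. Indeed, at any $\eta$ a slice to $\Gamma$ in the family of Lemma \ref{excess} is a germ of dimension at least $p-1$ that injects holomorphically into $\PP^{p-1}$. It is therefore mapped homeomorphically onto a neighborhood of $\eta$, and $j$ is holomorphic on it.

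Projection from $\tau(c)$ shows that $j^*\psi$ is the hyperplane class. Since $\cK\to\Delta$ is a submersion and $\PP^{p-1}$ is compact, $j$ is homotopic in $\cK$ to a continuous map into $K_t\simeq Y$, where $\psi=\cO_Y(1)$. So $\psi^{p-1}$ takes the value one on an integral homology class of $Y$. But $Y$ is $G(2,6)$, $\PP^3\times\PP^3$ or $\BS_5$, and $\psi^{p-1}$ is divisible by $14$, $10$ or $12$ respectively.
\end{proof}

\subsection{Recovering $S$}

The proofs of Theorems \ref{tA} and \ref{tB} are completed by the following proposition.

\begin{prop}
Suppose that for very general $x$, all planes through standard lines of $K_0$ are holomorphic. Then $X\simeq S$.
\end{prop}

We use Ochiai's theory \cite{Oc} in the following form. Let $M$ be an irreducible compact Hermitian symmetric space of rank at least two. A holomorphic field of cones, modeled on the cone of lines of $M$, carries a canonical Cartan connection that depends holomorphically on parameters. If the connection is flat, its developing map is a local isomorphism to $M$. Local automorphisms of $M$ that preserve the cones extend to $M$.

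\begin{proof}
{\bf Recovering $Y'$.}
Let $c$ be a very general point of a component $K$ of $K_0$, and let $c_t$ be a section of $\cK$ through it. For $t\ne0$ the lines of $K_t$ through $c_t$ define $Y'_t\subset\PP T_{c_t}K_t$. Let $Y'_0$ be the limit.

By Lemma \ref{limit}, along any arc tending to a point of $Y'_0$ these lines converge to the unique complete pencil $B\subset K$ with that direction. The curve $B$ is free, because $c$ is very general. Its normal bundle injects, via $d\tau$, into that of a line of $\PP T_xX$. So the normal bundle is $\cO(1)^{p'}\oplus\cO^e$. The deformations of $B$ through $c_t$ therefore form a family that is smooth over $\Delta$ and is immersed by the direction map. It follows that the $Y'_t$, including $Y'_0$, form a smooth projective family.

We claim that $Y'_0$ is projectively equivalent to $Y'$. This is clear for a pair of disjoint linear spaces. For $G(2,5)$ and $\BS_5$, the main theorem of \cite{HM} says that a smooth projective limit is isomorphic to $Y'$, and the isomorphism respects $\cO(1)$. For $\PP^1\times\PP^{m-3}$, the limit has dimension and degree $m-2\ge3$, and $h^0(\cO(1))\ge2m-4$. Its linearly normal embedding is thus a smooth variety of minimal degree, which must be the Segre variety \cite{EH}. Finally $Y'$ has no isomorphic projection, since its secant variety fills $\PP^{p-1}$. This proves the claim.

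\smallskip\noindent{\bf Recovering $Y$.}
Deforming this compact family of free curves through nearby points, we see that the cones of lines of the $K_t$ extend to a holomorphic field of cones of type $Y'$ near $c$ in $\cK$. We deduce that there are local isomorphisms $\delta_t:(K_t,c_t)\to Y$, holomorphic in $t$, which for $t\ne0$ extend to isomorphisms $K_t\simeq Y$.

If $Y$ is irreducible as a symmetric space, take developing maps. The connection is flat for $t=0$ by continuity.

If $Y=\PP^{k-1}\times\PP^{k-1}$, the cones define two transverse distributions, integrable by continuity. The map $\tau_t$ identifies their leaves through $c_t$ with open subsets of two linear spaces that vary holomorphically with $t$. We let $\delta_t$ be the projection onto the product of these leaves.

For $t\ne0$, the map $\tau_t\circ\delta_t^{-1}$ is induced by a linear isomorphism $A_t:T\to T_{x(t)}X_t$. After scaling, $A_t\to A\ne0$ along a sequence $t\to0$. Hence $\tau(K)$ has the same closure as the linear projection $A(Y)$.

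Moreover $K=K_0$. To see this, extend two standard lines of $K_0$ to sections of $\cK$, and join these in $K_t$ by chains of two lines, meromorphically in $t$. By Lemma \ref{limit} the chains converge to a connected curve in $K_0$.

\smallskip\noindent{\bf Recovering $S$.}
From here we follow \cite{HM}. The linear spans $W_x=A(T)$ of the varieties $\tau(K_0)$ define a saturated subsheaf $W\subset T_X$.

Deforming a general line through $x$ while fixing another of its points produces integral surfaces of $W$. Their tangent planes at $x$ give the general tangent lines of $\tau(K_0)$. So the Frobenius bracket $\Lambda^2W_x\to T_xX/W_x$ vanishes on the tangent lines of $A(Y)$. These span $\Lambda^2W_x$, since those of $Y$ span $\Lambda^2T$. Thus $W$ is integrable.

A general line avoids the singular locus of $W$ and lies in a leaf. By the Bott connection, $\det(T_X/W)$ has degree zero on it. Since ${\rm Pic}(X)=\ZZ L$, this line bundle is trivial. If $W\ne T_X$, it gives a nonzero holomorphic form of positive degree on $X$, contrary to the Hodge numbers. So $A$ is invertible.

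The field of cones of lines on $\cX\setminus X$ is meromorphic on $\cX$, and we have just shown that its value at a very general point of $X$ is projectively equivalent to $Y$. Outside codimension two, it is therefore a holomorphic section of a bundle with fiber $GL(T)/G_0$, where $G_0$ is the linear stabilizer of $Y$. As $G_0$ is reductive this fiber is affine, and the section extends to $\cX$ by Hartogs' theorem.

The resulting structure on $X$ is flat by continuity. Since $X$ is compact and simply connected, its developing map is a covering of $S$, hence an isomorphism.
\end{proof}

\begin{rema}
The hypotheses of Theorems \ref{tA} and \ref{tB} enter only in Proposition \ref{holo}. For $e\ge4$ the families of Lemma \ref{excess} need not fill $\PP^{p-1}$, and we do not know how to exclude them in general. Doing so would prove that every balanced space is nondeformable.
\end{rema}

\end{document}
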